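\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Biaxial and uniaxial nematic phases of hard boards in three dimensions}
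\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a gas of sufficiently anisotropic hard boards in $\R^3$ with six allowed orientations has a biaxial nematic phase, and that at lower densities it has a rod-like or a plate-like nematic phase, depending on the shape.
For $1\times k^\alpha\times k$ boards, this establishes all three nematic phases conjectured by Disertori--Giuliani--Jauslin, in the predicted ranges of density up to a logarithmic factor.
For $\alpha\ne\frac12$, it also identifies the phase in the region where they made no prediction.
In each regime we determine all periodic Gibbs measures.
The proof follows the two-scale cluster expansion method for hard rods and rectangles.
The new ingredient is a Peierls estimate, based on a multiscale container argument, that handles excluded regions of very different shapes simultaneously.
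\end{abstract}

\section{Introduction}

A particle with three unequal dimensions can order in more than one way.
By Onsager's excluded-volume mechanism~\cite{Ons}, elongated particles should align their long axes and flat particles their short axes.
These are the \textit{rod-like} ($N_+$) and \textit{plate-like} ($N_-$) uniaxial nematic phases.
In 1970, Freiser~\cite{Fre} predicted a third one, the \textit{biaxial} nematic phase ($N_b$), in which both axes are aligned while the centers remain disordered.

The simplest model in which all three can compete consists of hard rectangular boards whose edges are parallel to the coordinate axes, as in Zwanzig's model of rods~\cite{Zwa}.
We study this model at large anisotropy and low packing fraction.

\subsection{Background}

Biaxial order of board-like particles was predicted from mean-field theories by Shih--Alben~\cite{SA} and Straley~\cite{Str}, and has been observed in colloidal suspensions~\cite{vdP}.
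Density functional calculations~\cite{MVV} and simulations~\cite{Dus} indicate that it needs strong anisotropy in order to survive the competition with positionally ordered phases.

The rigorous theory began in two dimensions.
Ioffe--Velenik--Zahradn\'ik~\cite{IVZ} proved nematic order for polydisperse rods on $\Z^2$.
Disertori--Giuliani~\cite{DG} treated rods of a fixed large length, by coarse-graining to a contour model and applying the cluster expansion on two scales.
He~\cite{He} extended their result to rectangles and made it quantitative.
In three dimensions, liquid-crystalline order has recently been proved in lattice models with attractive interactions~\cite{He2,He3}.

The closest work to ours is that of Disertori--Giuliani--Jauslin~\cite{DGJ}, who considered $1\times k^\alpha\times k$ hard boards in $\R^3$ and conjectured their phase diagram.
Write the fugacity, which is comparable to the density here, as $z=k^{-\beta}$.
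For plates ($\alpha>\frac12$) they predicted $N_b$ for $1+\alpha<\beta<2$ and $N_-$ for $2<\beta<1+2\alpha$, and they left the nature of the region $1+2\alpha<\beta<2+\alpha$ undecided.
For rods ($\alpha<\frac12$) they predicted $N_+$ and $N_b$ phases.
They proved the existence of $N_-$ for $\alpha>\frac34$ and $3-\alpha<\beta<3\alpha$, and left the biaxial phase, the rod-like phase and the rest of the plate-like range open.
The obstacle, as they explain, is that the excluded regions are highly anisotropic, so the transition layers between ordered regions are hard to control by a paving with cubes.
To our knowledge, these problems have remained open, and a biaxial nematic phase has not been established in any hard-particle system.

\subsection{Method and main result}

Our main result takes the following form for the boards of~\cite{DGJ}.
It is a special case of Thm.~\ref{thm:main}, which allows arbitrary side lengths.

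\begin{theorem*}[Phase diagram]
Consider $1\times k^\alpha\times k$ hard boards with six orientations at fugacity $z=k^{-\beta}$, where $\alpha\in[0,1]$ and $\beta$ are fixed and $k$ is sufficiently large.
The extremal periodic Gibbs measures are exactly
\begin{enumerate}[label=(\alph*)]
\item six biaxial nematic states, if $1+\alpha<\beta<\min\{2,1+2\alpha\}$;
\item three rod-like nematic states, if $\alpha<\frac12$ and $1+2\alpha<\beta<2+\alpha$;
\item three plate-like nematic states, if $\alpha>\frac12$ and $2<\beta<2+\alpha$.
\end{enumerate}
All of them are invariant under every translation and have exponentially decaying correlations.
\end{theorem*}

The gas is isotropic for $\beta>2+\alpha$ by the classical low-density expansion~\cite{Rue}, and $\beta=1+\alpha$ corresponds to packing fractions of order one.
The theorem thus determines the phase diagram in $\{\beta>1+\alpha\}$ away from the phase boundaries.

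We keep the central idea of~\cite{DG,DGJ,He}.
At intermediate density, the oriented gas is dilute enough for its Mayer expansion to converge, yet dense enough that a change of orientation wastes a large excluded volume.
Our contour and polymer representations, and the induction that controls them, are adapted from these papers and from Pirogov--Sinai theory~\cite{Zah,BI}.

What has to be replaced is the Peierls estimate.
The earlier proofs decouple neighboring tiles or cubes, and for boards the error in doing so can exceed the cost of an interface.
We never decouple.
Instead, we enclose each configuration in a \textit{container}, a set of positions and orientations with few mutually excluding pairs, and proceed in three steps.
\begin{enumerate}
\item An inequality for random boards through a common point shows that the free volume lost by a container controls its regularity, at the scale of every orientation at once.
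\item This regularity makes the surface terms of the Mayer expansion a small fraction of the lost volume.
\item It also allows us to choose a container that is described by a few boxes, whose number is proportional to the lost volume.
\end{enumerate}
Containers originate in the work of Kleitman--Winston~\cite{KW} and Sapozhenko~\cite{Sap}, and were used for Peierls arguments on high-dimensional lattices by Galvin--Kahn~\cite{GK} and Peled--Spinka~\cite{PS}.
The third step runs such an algorithm on dyadic dilations of the boards, in the spirit of the coarse-graining of Fisher--Fr\"ohlich--Spencer~\cite{FFS}.

\subsection{Open problems}

We do not describe the transitions themselves, and the factor $\log k$ in the lower bounds on $z$ in Thm.~\ref{thm:main} is presumably unnecessary.
On the segment $\alpha=\frac12$, $2<\beta<\frac52$, the phases $N_+$ and $N_-$ have the same second virial coefficient, and we do not decide between them.
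Our proof also uses that there are finitely many orientations and that positions are continuous.
For rods of unit width on $\Z^3$, adjacent layers can order differently without losing volume~\cite{VDR}, so a different mechanism is needed there.

\section{Preliminaries}

\subsection{Model and main result}

\paragraph{Boards}
Fix $0<a\le b\le c$ with $k:=c/a\ge2$.
An \textbf{orientation} assigns the three labeled sides (short, middle, long) to the three coordinate axes.
Let $\cO$ be the set of six orientations, $\ell_i(o)$ the side that $o$ assigns to axis $i$, and $K_o:=\prod_i(-\ell_i(o)/2,\ell_i(o)/2)$.
A \textbf{board} is a point $p=(x,o)$ of $\cP:=\R^3\times\cO$, and it occupies $x+K_o$.
It lies \textbf{over} $\Lambda\subset\R^3$ if $x\in\Lambda$, and $U|_\Lambda$ is the part of $U\subset\cP$ over $\Lambda$.
We write $|\cdot|$ for Lebesgue measure on $\R^3$ or $\cP$, and $\#$ for cardinality.
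Distances are in the sup norm, and $\Lambda_R:=[-R,R)^3$.

Boards $(x,o)$ and $(x',o')$ overlap if and only if $x'-x\in K_o+K_{o'}$.
The \textbf{excluded volume} $V_{oo'}:=|K_o+K_{o'}|$ equals
\[
V_0:=8abc,\qquad V_+:=2c(a+b)^2,\qquad V_-:=2a(b+c)^2
\]
if, respectively, $o=o'$, only the long axes agree, or only the short axes agree.
In all other cases $V_{oo'}\ge bc^2$.
Note that $V_0\le V_\pm\le 8bc^2$ and $V_--V_+=2(c-a)(ac-b^2)$.

\paragraph{Gibbs measures}
A \textbf{configuration} $\omega$ is a set of pairwise non-overlapping boards.
Let $\lambda(\mathrm d\omega)$ be the measure $\sum_{n\ge0}\frac{z^n}{n!}\mathrm dp_1\cdots\mathrm dp_n$ restricted to configurations.
For bounded $U\subset\cP$, put $Z(U):=\lambda(\omega\subset U)$.
Under a \textbf{Gibbs measure}, for every bounded $\Lambda$, the conditional law of $\omega|_\Lambda$ given $\omega|_{\Lambda^c}$ is proportional to $\lambda$ on the configurations over $\Lambda$ that do not overlap $\omega|_{\Lambda^c}$.
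The measure is \textbf{periodic} if it is invariant under a full-rank lattice of translations.

\paragraph{Main result}
Given a constant $C_0$, we consider the regimes
\begin{align*}
(N_b):&\qquad \frac{C_0\log k}{\min\{V_+,V_-\}}\le z\le\frac1{C_0V_0},\\
(N_\pm):&\qquad \frac{C_0\log k}{bc^2}\le z\le\frac{\min\{V_\pm,\,V_\mp-V_\pm\}}{C_0V_\pm^2}.
\end{align*}
Each comes with a partition $\cQ$ of $\cO$ into \textbf{classes}.
In $(N_b)$ the classes are the six singletons.
In $(N_+)$ they are the three pairs with a common long axis, and in $(N_-)$ the three pairs with a common short axis.

\begin{theorem}[Nematic order]\label{thm:main}
There is an absolute constant $C_0$ such that, in each of the regimes $(N_b)$, $(N_+)$, $(N_-)$, there are Gibbs measures $\mu^q$, $q\in\cQ$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $\mu^q$ is invariant under all translations. A permutation $\varpi$ of the axes maps $\mu^q$ to $\mu^{\varpi q}$.
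\item The density $\rho^q_o$ of boards of orientation $o$ under $\mu^q$ satisfies
\[
(1-5/C_0)z\le\rho^q_o\le z\quad\text{if }o\in q,\qquad \rho_o^q\le k^{-8}z\quad\text{if }o\notin q.
\]
\item If $F,G$ are bounded local functions and $G_x$ is the translate of $G$ by $x$, then
\[
|\mu^q(FG_x)-\mu^q(F)\mu^q(G)|\le C_{F,G}\,e^{-\|x\|_\infty/(kc)}.
\]
\item Every periodic Gibbs measure is a convex combination of the $\mu^q$.
\end{enumerate}
\end{theorem}

By (i), the two orientations in $q$ have equal densities in the regimes $(N_\pm)$, so these states are indeed uniaxial.
The theorem in the introduction follows because $V_0\asymp k^{1+\alpha}$, $V_+\asymp k^{1+2\alpha}$, $V_-\asymp k^2$ and $bc^2=k^{2+\alpha}$.

From now on, $C$ denotes absolute constants that do not depend on $C_0$, and $C_0$ is taken large at the end.
In every regime $z\ge C_0\log k/(8bc^2)$ and $zV_0\le1/C_0$.
Hence
\begin{equation}\label{eq:basic}
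k\ge C_0,\qquad zbc^2\ge1,\qquad zc^3\le k^2 .
\end{equation}

\subsection{Weak and strong pairs}

In $(N_b)$, call a pair of distinct orientations \textbf{strong}.
In $(N_\pm)$, call it strong if it shares neither the long nor the short axis.
All other pairs, including $(o,o)$, are \textbf{weak}.
The smallest excluded volume $v$ of a strong pair satisfies
\begin{equation}\label{eq:v}
zv\ge\tfrac18C_0\log k,\qquad v\le8c^3.
\end{equation}

A \textbf{ground state} is a maximal subset of $\cO$ without strong pairs.
Let $\cG\supset\cQ$ be the set of ground states.
In $(N_b)$, $\cG=\cQ$.
In $(N_\pm)$, the weak pairs of distinct orientations form a hexagon, and $\cG$ consists of its six edges.
In either case all ground states have the same cardinality $m\in\{1,2\}$.

\begin{lemma}\label{lem:hex}
Let $g\ne g'$ be ground states, $o\in g$, and $i$ an axis.
Then some $o'\in g\triangle g'$ has $\ell_i(o')\ge\ell_i(o)$.
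\end{lemma}

\begin{proof}
If $o\notin g'$, take $o'=o$.
Otherwise $g\triangle g'=\{o_+,o_-\}$, where $o_+$ shares the long axis of $o$ and $o_-$ shares its short axis.
Take $o_+$ if $i$ is the long axis of $o$, and $o_-$ if not.
\end{proof}

We now define an auxiliary gas with weak interactions only.
Its Boltzmann factor is $\prod_{i<j}(1-f(p_i,p_j))$, where
\[
f((x,o),(x',o')):=\theta_{oo'}\one\{x'-x\in K_o+K_{o'}\}.
\]
We set $\theta_{oo'}=1$ if $o,o'$ are in the same class, and $\theta_{oo'}=0$ if they form a strong pair.
For the remaining pairs, which occur only in $(N_\pm)$, we define $\theta_{oo'}$ by
\begin{equation}\label{eq:theta}
\theta_{oo'}V_\mp=V_\pm+C_0zV_\pm^2.
\end{equation}
By assumption, the right side is at most $\min\{V_\mp,2V_\pm\}$.
Thus $0\le f\le1$ and
\[
\sup_p z\int f(p,p')\dd p'\le\eps\le4/C_0,
\]
where $\eps:=zV_0$ in $(N_b)$ and $\eps:=4zV_\pm$ in $(N_\pm)$.
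Let $Z^f(U)$ be the partition function of the auxiliary gas on $U$.
It equals $Z(U)$ if any two overlapping boards of $U$ are in the same class.

\subsection{Cluster expansion tools}

\subsubsection{The auxiliary gas}

Let $\varphi(p_1,\dots,p_n):=\sum_G\prod_{ij\in G}(-f(p_i,p_j))$, summed over connected graphs on $\{1,\dots,n\}$.
For a Borel set $U\subset\cP$, define
\[
\pi_U^{(n)}(x):=\frac{z^n}{n!}\sum_{o\in\cO}\int\varphi((x,o),p_2,\dots,p_n)\,\one_U(x,o)\prod_{i=2}^n\one_U(p_i)\dd p_i,\qquad
\pi_U:=\sum_{n\ge1}\pi_U^{(n)}.
\]
We use two classical facts for repulsive interactions~\cite{Pen,Rue}.
The first is the tree-graph inequality
\begin{equation}\label{eq:tree}
|\varphi(p_1,\dots,p_n)|\le\sum_{\text{trees }T}\ \prod_{ij\in T}f(p_i,p_j).
\end{equation}
It gives $|\pi_U^{(n)}|\le6z(e\eps)^{n-1}$, even with $|\varphi|$ in place of $\varphi$.
The second is that $\log Z^f(U)=\int\pi_U(x)\dd x$ for bounded $U$ when $e\eps<1$.
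Note that $\pi^{(n)}_U(x)$ depends only on the part of $U$ within distance $(n-1)c$ of $x$.

For $g\in\cG$, the function $\pi_{\R^3\times g}$ is a constant $\fp_g$.
By symmetry, it has the same value $\fp$ for all $g\in\cQ$, and the same is true order by order.
In $(N_\pm)$ we have $\fp_{\{o,o'\}}=2z-z^2(V_0+\theta_{oo'}V_{oo'})+O(z\eps^2)$.
So \eqref{eq:theta} gives, for $g\in\cG\setminus\cQ$,
\begin{equation}\label{eq:gap}
\fp-\fp_g\ge(C_0-C)z^3V_\pm^2\ge z/k^2,
\end{equation}
because $zV_\pm\ge zV_0\ge8/k$.
Finally, if $U$ agrees with $\R^3\times q$ outside a bounded set, where $q\in\cQ$, then dominated convergence gives
\begin{equation}\label{eq:F}
\lim_{M\to\infty}\log\frac{Z^f(U|_{\Lambda_M})}{Z(\Lambda_M\times q)}=\cF(U):=\int(\pi_U(x)-\fp)\dd x.
\end{equation}

\subsubsection{Polymer models}

Let $N=2^J$ be the power of two in $[k,2k)$, and fix any $L\in[4Nc,8Nc]$.
A \textbf{block} is a cube $Lx+[0,L)^3$ with $x\in\Z^3$.
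Two blocks are \textbf{adjacent} if they are distinct and their closures meet.
We write $B^\nu$ for the union of the blocks within $\nu$ steps of $B$.
For a finite connected set $X$ of blocks, the finite components of its complement are its \textbf{holes}, and $\overline X$ is $X$ with the holes filled in.

Our polymers are such sets $X$, decorated with labels, and at most $C^n$ polymers with $n$ blocks contain a given block.
Two polymers are \textbf{compatible} if they are disjoint and not adjacent.
We use the following case of the Koteck\'y--Preiss theorem, obtained by taking the auxiliary functions $\#X$ and $16\,\#X\log k$.

\begin{theorem}[Cluster expansion, \cite{KP,Uel}]\label{thm:KP}
Let $k$ exceed an absolute constant, and let complex weights satisfy $|w(X)|\le k^{-17\#X}$.
For every finite set of polymers, the sum of $\prod w(X)$ over its pairwise compatible subfamilies equals $\exp\sum_\cC\Psi(\cC)$.
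Here $\cC$ runs over multisets from that set with connected union (clusters), and $\Psi(\cC)$ is $\prod_{X\in\cC}w(X)$ times a coefficient depending only on the incompatibilities and multiplicities in $\cC$.
With $\|\cC\|:=\sum_{X\in\cC}\#X$, for every block $B$,
\begin{equation}\label{eq:KP}
\sum_{\cC\text{ covering }B}|\Psi(\cC)|\,k^{16\|\cC\|}\le1.
\end{equation}
\end{theorem}

A cluster \textbf{surrounds} $B$ if $B\in\overline X$ for some $X\in\cC$.
It then lies within $\|\cC\|-1$ steps of $B$.
Hence \eqref{eq:KP} implies, for $n\ge1$,
\begin{equation}\label{eq:surround}
\sum_{\cC\text{ surrounding }B,\ \|\cC\|\ge n}|\Psi(\cC)|\le k^{-15n}.
\end{equation}

\section{Contour and polymer representations}\label{sec:rep}

In this section we rewrite the partition function as a polymer partition function.
Fix $q\in\cQ$, and let $R\ge2L$ be a multiple of $L$.
Let $\mu_R^q$ be the probability measure proportional to $\lambda$ on configurations in $(\Lambda_R\times\cO)\cup(\Lambda_{2R}\times q)$.
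It satisfies the Gibbs condition in $\Lambda_R$.

To generate expectations we use sources.
Fix an integer $\nu\ge0$ and put $\delta:=k^{-20(2\nu+1)^3}$.
A \textbf{source} is a family $h=(h_B)$ of measurable complex functions such that $|h_B|\le\delta$ and $h_B$ depends only on the boards over $B^\nu$.
It is \textbf{localized} if at most two of the $h_B$ are nonzero.
It is \textbf{covariant} if the family is invariant under $L\Z^3$ and under permutations of the axes.
Define
\[
Z_R(h):=\int\lambda(\mathrm d\omega)\prod_{B^\nu\subset\Lambda_{R-L}}(1+h_B(\omega)),
\]
integrated over the same configurations as $\mu_R^q$.

\subsection{Contours}

A \textbf{profile} $\sigma$ assigns to each block a spin in $\cQ\cup\{0,*\}$, and is equal to a fixed class outside a finite set.
A configuration is \textbf{compatible} with $\sigma$ if, for every block $B$, the boards over $B$
\begin{itemize}
\item all have orientation in $\sigma(B)$, if $\sigma(B)\in\cQ$ (there may be none);
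\item are absent, if $\sigma(B)=0$;
\item belong to at least two different classes, if $\sigma(B)=*$.
\end{itemize}
An empty block is compatible with every spin except $*$.
As in~\cite{DG,DGJ}, we correct this overcounting by a factor $1-\#\cQ$ for each spin $0$.

A block is \textbf{correct} if it and its $26$ neighbors have the same spin, and this spin is a class.
Let $\cA_\sigma\subset\cP$ contain, over each block $B$, the orientations in $\sigma(B)$ if $\sigma(B)\in\cQ$, none if $\sigma(B)=0$, and all six if $\sigma(B)=*$.
Since $L>c$,
\begin{equation}\label{eq:dagger}
\text{two overlapping boards of $\cA_\sigma$ in different classes both lie over incorrect blocks.}
\end{equation}

Expand $Z_R(h)$ as a sum over profiles equal to $q$ outside $\Lambda_R$ and over sets $\fm$ of \textbf{marked} blocks, at which the term $h_B$ is chosen.
The \textbf{core} is the union of the incorrect blocks and the cubes $B^\nu$, $B\in\fm$.
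A \textbf{contour} $\gamma$ is a connected component of the core, together with its spins and marks.

If $X$ is a finite connected set of blocks, then within each component of its complement the blocks adjacent to $X$ form a connected set (see~\cite{Tim} or~\cite[Ch.~7]{FV}).
If these blocks are correct, they share a spin, which we call the \textbf{label} of the component.
The label of the infinite component is the \textbf{type} of $X$.
Extending the spins of a contour $\gamma$ by its labels gives a profile $\sigma^\gamma$.
The incorrect blocks of $\sigma^\gamma$ are exactly the incorrect blocks of $\sigma$ in $\gamma$.

\subsection{Contour representation}

Fix $\sigma$, $\fm$ and the configuration $\omega$ over the core.
The remaining boards range over the set $U$ of boards of $\cA_\sigma$ that lie over $\Lambda_{2R}$ but not over the core, and do not overlap $\omega$.
By \eqref{eq:dagger}, they contribute $Z^f(U)=\exp\int\pi_U$.
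We split $\pi_U$ into its \textbf{short} part $\pi^{\mathrm s}_U:=\sum_{n\le N}\pi_U^{(n)}$ and its \textbf{long} part.

For a contour $\gamma$, let $U_\gamma$ be the set of boards of $\cA_{\sigma^\gamma}$ that do not lie over $\gamma$ and do not overlap $\omega|_\gamma$.
With $\fp^{\mathrm s}$ the short part of $\fp$, put
\[
H(\gamma,\omega):=\int(\pi^{\mathrm s}_{U_\gamma}(x)-\fp^{\mathrm s})\dd x.
\]
The value $\pi_U^{\mathrm s}(x)$ depends only on the spins and core boards within distance $Nc\le L/4$ of $x$.
Distinct contours are at distance at least $L$, and all of them lie in $\Lambda_{R+L}$.
Therefore
\[
\int\pi_U^{\mathrm s}=c_R+\sum_\gamma H(\gamma,\omega),\qquad c_R:=\int\pi^{\mathrm s}_{\Lambda_{2R}\times q}.
\]
The integral of the long part equals $\sum_Y\Phi(Y)$, where $\Phi(Y)$ collects the terms with $n>N$ whose centers occupy exactly the blocks of $Y$.
Only finite connected $Y$ contribute.
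The quantity $\Phi(Y)$ depends only on the spins in $Y$ and on the part of the core, with its boards, that lies in or next to $Y$.

Expand $\prod_Y[1+(e^{\Phi(Y)}-1)]$ as a sum over families $\cY$ of sets $Y$.
A \textbf{dressed contour} $X$ is a connected component of the union of the core and the sets in $\cY$, together with the labels of its complement.
Its weight is
\begin{equation}\label{eq:zeta}
\zeta(X):=\sum_{\sigma,\fm,\cY}(1-\#\cQ)^{\#\{\sigma=0\}}\int\lambda(\mathrm d\omega)\prod_{B\in\fm}h_B(\omega)\prod_\gamma e^{H(\gamma,\omega)}\prod_{Y\in\cY}\bigl(e^{\Phi(Y)}-1\bigr).
\end{equation}
Here $\sigma$ is given by the labels outside $X$, and the sum is over those $(\sigma,\fm,\cY)$ for which $X$ is the union of the core and the sets in $\cY$.
The integral is over configurations over the core that are compatible with $\sigma$ there.

We take \eqref{eq:zeta} in infinite volume.
The weight $\zeta_R$ is defined in the same way with three restrictions: $\sigma=q$ on the blocks outside $\Lambda_R$ that are in or next to $X$, marks satisfy $B^\nu\subset\Lambda_{R-L}$, and $\Phi$ counts only boards over $\Lambda_{2R}$.
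Then $\zeta_R(X)=\zeta(X)$ if $X\subset\Lambda_{R-L}$, and $\zeta_R(X)=0$ unless $X\subset\Lambda_{2R}$.

A pairwise compatible family of dressed contours is \textbf{$q$-matching} if the labels agree on each component of the complement of its union, and equal $q$ on the infinite one.
Since the complement of $\Lambda_R$ is connected, the first restriction above forces $\sigma=q$ on all of it.
We obtain
\begin{equation}\label{eq:contourrep}
Z_R(h)=e^{c_R}\sum_{q\text{-matching families}}\ \prod_X\zeta_R(X).
\end{equation}

\subsection{Polymer representation}

Let $I$ be a hole, and let $\partial I$ consist of the blocks of $I$ adjacent to its complement.
For $q'\in\cQ$, let $\Xi(I\mid q')$ be the sum of $\prod\zeta(X)$ over $q'$-matching families in $I\setminus\partial I$.
For $X$ of type $q'$ whose holes $I$ have labels $q_I$, put
\begin{equation}\label{eq:w}
w(X):=\zeta(X)\prod_I\frac{\Xi(I\mid q_I)}{\Xi(I\mid q')},
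\end{equation}
and define $w_R$ with $\zeta_R(X)$ in place of $\zeta(X)$.
Lem.~\ref{lem:w} will show that the denominators do not vanish.

Sum first over the outermost contours, multiply and divide by $\Xi(I\mid q')$ in each hole, and iterate.
This shows that $\Xi(I\mid q')$ is the partition function of the polymers of type $q'$ in $I\setminus\partial I$ with weights $w$.

The same procedure applies to \eqref{eq:contourrep}.
Indeed, a hole with label different from $q$ lies in $\Lambda_R$, so the contours inside it lie in $\Lambda_{R-L}$, where $\zeta_R=\zeta$.
Thus
\begin{equation}\label{eq:polymerrep}
Z_R(h)=e^{c_R}\sum_{\text{compatible families of type }q}\ \prod_Xw_R(X).
\end{equation}
The weights $w(X)$ and $w_R(X)$ depend on $h_B$ only if $B\in\overline X$.

\section{Peierls estimates}

The main result of this section bounds the total weight of a profile.

\begin{proposition}\label{prop:main}
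Let $\sigma$ be a profile that equals $q\in\cQ$ outside a finite set and has $n$ incorrect blocks.
Let $Z_M(\sigma)$ be the $\lambda$-measure of the configurations over $\Lambda_M$ compatible with $\sigma$.
Then
\[
\limsup_{M\to\infty}\frac{Z_M(\sigma)}{Z(\Lambda_M\times q)}\le k^{-20n}.
\]
\end{proposition}

The case $n=0$ is trivial.
We fix $\sigma$ with $n\ge1$ until the end of Sec.~\ref{sec:proofmain}.

\subsection{Setup}

A Borel set $U\subset\cA_\sigma$ is \textbf{adapted} if it agrees with $\cA_\sigma$ over the correct blocks.
For $r\ge1$, $p=(x,o)$ and a strong pair $(o,o')$, the \textbf{cell} at scale $r$ is
\[
E_r(p,o'):=\bigl(x+r(K_o+K_{o'})\bigr)\times\{o'\}.
\]
Its measure is at least $r^3v$.
Define
\[
d_r(p,U):=\max_{o'}\frac{|U\cap E_r(p,o')|}{|E_r(p,o')|},\qquad
e_r(U):=\int_U\sum_{o'}\frac{|U\cap E_r(p,o')|}{|E_r(p,o')|}\dd p,
\]
where $o'$ runs over the at most five strong partners of the orientation of $p$.

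Set $\eta:=10^{-5}$.
A \textbf{container} is an adapted set $U$ with $d_1(p,U)\le\eta$ for every $p\in U$.
It is a container \textbf{for} $\omega$ if $\omega\subset U$.

For adapted $U$, write
\[
U(x):=\{o:(x,o)\in U\},\qquad \Omega_g:=\{x:U(x)=g\}\quad(g\in\cG).
\]
Let $\Omega_\times:=\{x:U(x)\notin\cG\}$, and let $\Omega_{\mathrm u}$ be the union of the $\Omega_g$ with $g\notin\cQ$.
The \textbf{excess} and the \textbf{cost} of $U$ are
\[
\ex(U):=\int(\#U(x)-m)\dd x,\qquad \cE(U):=-\ex(U)+8e_1(U).
\]

Let $\xi_o$, $o\in\cO$, be independent and uniform in $K_o$.
Define the random set $S_r(x)$ and the \textbf{defect} $D_r(U)$ by
\[
S_r(x):=\{o:(x+r\xi_o,o)\in U\},\qquad D_r(U):=\int\mathbb P(S_r(x)\notin\cG)\dd x,\qquad D(U):=D_1(U).
\]
For $r=1$, we are sampling one board of each orientation through the point $x$.
We will use twice that
\begin{equation}\label{eq:density}
r(\xi_{o'}-\xi_o)\text{ takes values in }r(K_o+K_{o'})\text{ and has density at most }8/(r^3V_{oo'})\qquad(o\ne o').
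\end{equation}
This holds because the density is at most $\prod_i(r\max\{\ell_i(o),\ell_i(o')\})^{-1}$.

\subsection{Estimates for adapted sets}

\begin{lemma}[Excluded volume]\label{lem:cost}
If $U$ is adapted, then $0\le D(U)\le\cE(U)$.
\end{lemma}

\begin{proof}
Let $s(S)$ be the number of unordered strong pairs in $S\subset\cO$.
Deleting one element of each such pair leaves at most $m$ elements, so $m-\#S+s(S)\ge0$.
If $s(S)=0$ and $S\notin\cG$, then $\#S<m$.
Hence
\[
\one\{S\notin\cG\}\le m-\#S+2s(S).
\]
Put $S=S_1(x)$, take expectations, and integrate over $x$.
The term $m-\#S$ gives $-\ex(U)$.
By \eqref{eq:density}, the term $s(S)$ gives at most $4e_1(U)$.
\end{proof}

\begin{lemma}[Regularity]\label{lem:reg}
Let $U$ be adapted, $D=D(U)$ and $r\ge1$.
Put $u_o:=\one_U(\cdot,o)$ and $\tau_o(t):=\|u_o(\cdot+t)-u_o\|_{L^1}$.
\begin{enumerate}[label=(\roman*)]
\item If $t\in rK_o$, then $\tau_o(t)\le CrD$.
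\item $|\Omega_\times|\le CD$, $D_r(U)\le CrD$, and $e_r(U)\le CrD$.
\item If $o\in g\in\cG$ and $t\in K_o$, then $|\{x\in\Omega_g:x+t\notin\Omega_g\}|\le CD$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (i)]
Replace $\xi_o$ by an independent copy $\xi'_o$.
If this changes $S_1(x)$, it changes its cardinality by one, so one of the two versions is not a ground state.
Hence $\mathbb E\,\tau_o(\xi_o-\xi_o')\le2D$.
The density of $\xi_o-\xi'_o$ is at least $1/(8|K_o|)$ on $K_o$, so $\int_{K_o}\tau_o\le16|K_o|D$.

For $t\in K_o$, average the inequality $\tau_o(t)\le\tau_o(s)+\tau_o(t-s)$ over $s\in K_o\cap(t+K_o)$.
This set has measure at least $|K_o|/8$, so $\tau_o(t)\le256D$.
Subadditivity of $\tau_o$ gives the claim for all $r\ge1$.
\end{proof}

\begin{proof}[Proof of (ii)]
By (i), $\int\mathbb P(S_r(x)\ne U(x))\dd x\le CrD$.
Taking $r=1$ bounds $|\Omega_\times|$, and then general $r$ bounds $D_r(U)$.
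For a strong pair $(o,o')$, $s\in rK_o$ and $s'\in rK_{o'}$,
\[
\int u_o(x-s)u_{o'}(x+s')\dd x\le|\Omega_\times|+\tau_o(s)+\tau_{o'}(s')\le CrD,
\]
since $u_ou_{o'}$ vanishes outside $\Omega_\times$.
The left side depends only on $s+s'$.
Averaging it over $s+s'\in r(K_o+K_{o'})$ and summing over strong pairs gives $e_r(U)$.
\end{proof}

\begin{proof}[Proof of (iii)]
Moving along one axis at a time, we may assume that $t$ is parallel to axis $i$.
Suppose that $x\in\Omega_g$ and $x+t\notin\Omega_g\cup\Omega_\times$.
By Lem.~\ref{lem:hex}, $u_{o'}(x+t)\ne u_{o'}(x)$ for some $o'$ with $\ell_i(o')\ge\ell_i(o)$.
For such $o'$ we have $t\in K_{o'}$, so (i) and (ii) apply.
\end{proof}

\subsection{The partition function of a container}

\begin{lemma}\label{lem:Z}
If $U$ is a container, then
\[
\limsup_{M\to\infty}\log\frac{Z(U|_{\Lambda_M})}{Z(\Lambda_M\times q)}\le-\frac{zv}2\cM(U),\qquad\text{where }\cM(U):=\frac{\cE(U)}v+\frac{|\Omega_{\mathrm u}|}{L^3}.
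\]
\end{lemma}

\begin{proof}
We first remove the strong interactions and then estimate the auxiliary gas.

\smallskip\noindent\textit{Step 1: strong interactions.}
Let $f^*(p,p'):=32/(zV_{oo'})$ if $p,p'$ overlap and their orientations $o,o'$ form a strong pair, and $f^*:=0$ otherwise.
By \eqref{eq:v}, $f^*\le1$.
For $s\in[0,1]$, let $Z_s$ and $\langle\cdot\rangle_s$ be the partition function and expectation of the gas on $U|_{\Lambda_M}$ with $f_s:=f+sf^*$ in place of $f$.
Then $Z(U|_{\Lambda_M})\le Z_1$ and $Z_0=Z^f(U|_{\Lambda_M})$.
Moreover,
\[
-\frac{\mathrm d}{\mathrm ds}\log Z_s=\frac{z^2}2\iint f^*(p,p')\Bigl\langle\prod_{p''\in\omega}(1-f_s(p,p''))(1-f_s(p',p''))\Bigr\rangle_s\dd p\dd p',
\]
with $p,p'$ ranging over $U|_{\Lambda_M}$.

A repulsive gas has density at most $z$.
Since $U$ is a container, $z\int_Uf_s(p,p'')\dd p''\le\eps+160\eta$ for $p\in U$.
The expectation is therefore at least $1-2(\eps+160\eta)\ge\frac12$.
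By \eqref{eq:dagger}, $\iint f^*=32e_1(U)/z$ for large $M$.
Thus $\log Z_1\le\log Z_0-8ze_1(U)$, and by \eqref{eq:F} the limit superior in the lemma is at most $\cF(U)-8ze_1(U)$.

\smallskip\noindent\textit{Step 2: weak interactions.}
Write $D=D(U)$, and let a prime denote the sum of the terms of order at least two.
Since $\pi_U^{(1)}(x)=z\,\#U(x)$,
\begin{equation}\label{eq:Fsplit}
\cF(U)=z\,\ex(U)+\int_{\Omega_\times}(\pi'_U-\fp')+\sum_{g\in\cG\setminus\cQ}(\fp_g-\fp)|\Omega_g|+\sum_{g\in\cG}\int_{\Omega_g}(\pi_U'-\fp_g').
\end{equation}
The second term is at most $C\eps zD$ by Lem.~\ref{lem:reg}(ii).
The third is at most $-zk^{-2}|\Omega_{\mathrm u}|$ by \eqref{eq:gap}.

Consider the last term, and write $p_i=(x_i,o_i)$.
A tuple $(p_1,\dots,p_l)$ with $x_1\in\Omega_g$ contributes only if it is contained in exactly one of $U$ and $\R^3\times g$.
These sets agree over $\Omega_g$, so some center lies outside $\Omega_g$.
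Every tree in \eqref{eq:tree} then has an edge $ij$ such that
\begin{equation}\label{eq:cross}
x_i\in\Omega_g,\qquad x_j\notin\Omega_g,\qquad o_i\in g,\qquad\text{and}\quad(o_j\in g\text{ or }p_j\in U).
\end{equation}
Fix $o_i$, $o_j$ and $x_j-x_i=s+s'$, with $s\in K_{o_i}$ and $s'\in K_{o_j}$.
Put $y:=x_i+s=x_j-s'$.
Then \eqref{eq:cross} implies one of the following:
\begin{itemize}
\item $x_i\in\Omega_g$ and $x_i+s\notin\Omega_g$, where $o_i\in g$;
\item $y\in\Omega_g$ and $y+s'\notin\Omega_g$, where $o_j\in g$;
\item $x_j\in\Omega_{g'}$ and $x_j-s'\notin\Omega_{g'}$, for a ground state $g'\ni o_j$;
\item $x_j\in\Omega_\times$.
\end{itemize}
By Lem.~\ref{lem:reg}, each case confines $x_i$ to a set of measure at most $CD$.
So the integral of $z^2f(p_i,p_j)$ over pairs satisfying \eqref{eq:cross} is at most $C\eps zD$.
Each of the other $l-2$ vertices of the tree contributes a factor of at most $\eps$.
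The last term of \eqref{eq:Fsplit} is therefore bounded in absolute value by
\[
C\eps zD\sum_{l\ge2}\frac{2(l-1)\,l^{l-2}}{l!}\eps^{l-2}\le C\eps zD.
\]

Combining the two steps gives the bound $-z\cE(U)+C\eps zD-zk^{-2}|\Omega_{\mathrm u}|$.
We conclude using $D\le\cE(U)$, $C\eps\le\frac12$ and $L^3\ge k^2v$.
\end{proof}

\subsection{Encoding of containers}

A \textbf{brick} is a set $Q\times\{o\}$, where $Q$ is an open box with sides at most $L$ and corners in $(\eta a/6)\Z^3$, contained in the union of the incorrect blocks and their neighbors.
Since $L/a\le16k^2$, there are at most $Cnk^{12}$ bricks.
A cell $E$ at scale $r\le N$ has sides between $2a$ and $L/2$.
If it meets an incorrect block, it therefore contains a brick $E^\circ$ with
\begin{equation}\label{eq:brick}
|E\setminus E^\circ|\le\eta|E|/2.
\end{equation}

The first lemma turns any adapted superset of $\omega$ into a container.

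\begin{lemma}[Pruning]\label{lem:prune}
Let $\omega$ be a configuration contained in an adapted set $W$.
There is a set $T$ of bricks such that, with $A:=W\setminus\bigcup T$, the set $U:=\{p\in A:d_1(p,A)\le\eta\}$ is a container for $\omega$, and $\#T\le C|W\setminus U|/v$.
\end{lemma}

\begin{proof}
Start with $A=W$.
While some $p\in\omega$ has a cell $E=E_1(p,o')$ with $|A\cap E|>\eta|E|$, add $E^\circ$ to $T$ and delete it from $A$.
By \eqref{eq:dagger}, $A\cap E$ lies over incorrect blocks, so $E^\circ$ exists and $A$ remains adapted.
No board of $\omega$ is deleted, since every board in $E$ overlaps $p$.
By \eqref{eq:brick}, each step deletes measure at least $\eta v/2$.
Hence the process stops, and the bound on $\#T$ follows.

At the end, $\omega\subset U$.
By \eqref{eq:dagger}, boards of $A$ over correct blocks have $d_1(p,A)=0$, so $U$ is adapted.
Finally, $d_1(p,U)\le d_1(p,A)\le\eta$ for $p\in U$.
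\end{proof}

In particular, taking $W=\cA_\sigma$ shows that every configuration compatible with $\sigma$ has a container.

The second lemma approximates a container by a set with a short description.
For $W\subset\cP$, let $[W]$ be the adapted set that equals $W\cap\cA_\sigma$ over the incorrect blocks.
If $U$ is adapted, then passing from $W$ to $[W]$ enlarges neither $U\setminus W$ nor $W\setminus U$.

A \textbf{code} consists of a ground state $g(B)$ for each incorrect block $B$, and sets of bricks $T_J,\dots,T_0$.
Put $g(B):=\sigma(B)$ for correct blocks.
The code is decoded by setting $W_J:=[\bigcup_BB\times g(B)]$ and, for $j=J,\dots,0$,
\begin{equation}\label{eq:decode}
A_j:=W_j\setminus\textstyle\bigcup T_j,\qquad W_{j-1}:=\bigl[\{p\in\cP:d_{2^j}(p,A_j)\le\tfrac1{80}\}\bigr].
\end{equation}
Its \textbf{output} is $W_{-1}$.

\begin{lemma}[Encoding]\label{lem:code}
Let $U$ be a container for a configuration $\omega$ compatible with $\sigma$, and let $D=D(U)$.
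\begin{enumerate}[label=(\roman*)]
\item There is a code with $\sum_j\#T_j\le CD/v$ whose output $W$ satisfies $U\subset W$ and $|W\setminus U|\le CD$.
\item $n\le CD/v+2|\Omega_{\mathrm u}|/L^3$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (i)]
We choose the code from the largest scale downward, and track the errors
\[
\alpha_j:=|U\setminus W_j|,\qquad\beta_j:=|W_j\setminus U|.
\]

\smallskip\noindent\textit{Step 1: the largest scale.}
A vector of length at most $2L$ lies in $(5L/a)K_o$ for every $o$.
So Lem.~\ref{lem:reg}(i) gives
\begin{equation}\label{eq:poincare}
\iint_{\|x-y\|_\infty\le2L}\one\{U(x)\ne U(y)\}\dd x\dd y\le Ck^2L^3D.
\end{equation}
Choose $g(B)\in\cG$ to minimize $\kappa(B):=|B\setminus\Omega_{g(B)}|$.
For correct blocks this is $\sigma(B)$.
For each $x\in B\setminus\Omega_\times$, the set of $y\in B$ with $U(y)\ne U(x)$ has measure at least $\kappa(B)$.
Hence
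\[
\kappa(B)\le|B\cap\Omega_\times|+L^{-3}\iint_{B\times B}\one\{U(x)\ne U(y)\}\dd x\dd y.
\]
Summing over $B$ gives
\begin{equation}\label{eq:top}
\alpha_J+\beta_J\le6\sum_B\kappa(B)\le Ck^2D\le C4^JD.
\end{equation}

\smallskip\noindent\textit{Step 2: choice of $T_j$.}
Let $r=2^j$, and start with $A=W_j$.
While there is a cell $E$ at scale $r$ with
\[
|U\cap E|\le\eta|E|\quad\text{and}\quad|A\cap E|>|E|/80,
\]
add $E^\circ$ to $T_j$ and delete it from $A$.
Such a cell meets $W_j\setminus U$, which lies over incorrect blocks, so $E^\circ$ exists.
Each step deletes measure at least $|E|/160$ from $A\setminus U$, and at most $\eta|E|$ from $A\cap U$.
The process therefore stops, with
\begin{equation}\label{eq:Tj}
\#T_j\le\frac{160\beta_j}{8^jv},\qquad|U\setminus A_j|\le\alpha_j+160\eta\beta_j.
\end{equation}

When it stops, $d_r(p,U)\le\eta$ implies $d_r(p,A_j)\le\frac1{80}$.
For $j=0$ this gives $U\subset W_{-1}$, because $U$ is a container.
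For every $j$, Markov's inequality and Lem.~\ref{lem:reg}(ii) give
\begin{equation}\label{eq:alpha}
\alpha_{j-1}\le e_r(U)/\eta\le C2^jD.
\end{equation}

\smallskip\noindent\textit{Step 3: bound on $\beta_{j-1}$.}
Let $p=(y,o)\notin U$ satisfy $d_r(p,A_j)\le\frac1{80}$.
Put $x:=y-r\xi_o$ and $p_{o'}:=(x+r\xi_{o'},o')$.
By \eqref{eq:density}, the probability that $p_{o'}\in A_j$ for some strong partner $o'$ of $o$ is at most $5\cdot\frac8{80}=\frac12$.

Now $o\notin S_r(x)$.
If $S_r(x)$ is a ground state, then by maximality it contains a strong partner $o'$ of $o$, and $p_{o'}\in U$.
So with probability at least $\frac12$, either $S_r(x)\notin\cG$ or some $p_{o'}$ lies in $U\setminus A_j$.
Integrating over $y$ and summing over $o$, we get
\begin{equation}\label{eq:beta}
\beta_{j-1}\le12\bigl(D_r(U)+|U\setminus A_j|\bigr)\le C2^jD+12\alpha_j+\tfrac18\beta_j,
\end{equation}
where we used \eqref{eq:Tj} and $1920\eta\le\frac18$.

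\smallskip\noindent\textit{Step 4: iteration.}
By \eqref{eq:top} and \eqref{eq:alpha}, $\alpha_j\le C4^jD$ for $0\le j\le J$.
Then \eqref{eq:beta} reads
\[
4^{-(j-1)}\beta_{j-1}\le CD+\tfrac12\,4^{-j}\beta_j.
\]
With \eqref{eq:top}, this gives $\beta_j\le C4^jD$ for $-1\le j\le J$.
In particular $\beta_{-1}\le CD$.
By \eqref{eq:Tj}, $\#T_j\le C2^{-j}D/v$, which is summable in $j$.
\end{proof}

\begin{proof}[Proof of (ii)]
We use the code just constructed.
Call $B$ \textbf{rough} if $\kappa(B)\ge L^3/2$, or a neighbor $B'$ has $g(B')\ne g(B)$, or $B$ meets a brick of the code.
Two adjacent blocks with $\kappa<L^3/2$ and different values of $g$ contribute at least $L^6/4$ to \eqref{eq:poincare}.
A brick meets at most eight blocks.
Together with \eqref{eq:top} and (i), this bounds the number of rough blocks by
\[
Ck^2D/L^3+CD/v\le CD/v.
\]
So all but $CD/v$ of the incorrect blocks $B$ have no rough block in $B^2$.

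Fix such a $B$.
On $B^2$, the function $g$ has a constant value $g_0$, and $\Omega_{g_0}$ fills more than half of each block.
Since $U\subset\cA_\sigma$, each of these blocks has spin $g_0$ or $*$.
Consequently, the operation $[\,\cdot\,]$ does not change $\R^3\times g_0$ over $B^2$, and $W_J$ agrees with $\R^3\times g_0$ there.

Suppose that $W_j$ agrees with $\R^3\times g_0$ over a cube inside $B^2$.
Then so does $A_j$, as no brick meets $B^2$.
For $p$ over this cube at distance more than $2^jc$ from its boundary, $d_{2^j}(p,A_j)$ is $0$ if the orientation of $p$ is in $g_0$, and $1$ otherwise.
So $W_{j-1}$ agrees with $\R^3\times g_0$ over the smaller cube.
Since $\sum_j2^jc<L/2$, the output $W_{-1}\supset\omega$ agrees with $\R^3\times g_0$ over $B^1$.

Because $B$ is incorrect, the blocks of $B^1$ cannot all have spin $g_0$.
One of them has spin $*$, and so carries boards of $\omega$ from two classes.
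Hence $g_0\notin\cQ$ and $|B\cap\Omega_{\mathrm u}|\ge L^3/2$.
There are at most $2|\Omega_{\mathrm u}|/L^3$ such blocks.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:proofmain}

Let $\omega$ be a finite configuration compatible with $\sigma$.
Costs are nonnegative, so we can choose a container $U_0$ for $\omega$ whose cost is within $v$ of the infimum over all containers for $\omega$.
Lem.~\ref{lem:code}(i), applied to $U_0$, gives a code with output $W\supset\omega$.
Lem.~\ref{lem:prune} then gives a set $T$ of bricks and another container $U$ for $\omega$.
The set $U$ is determined by the \textbf{extended code} $(g,T_J,\dots,T_0,T)$.

We bound the total number $t$ of bricks in the extended code in terms of $U$.
By Lem.~\ref{lem:cost} and the choice of $U_0$,
\[
D(U_0)\le\cE(U_0)\le\cE(U)+v.
\]
Lem.~\ref{lem:reg}(ii) gives $\ex(U_0)\le CD(U_0)$, and $-\ex(U)\le\cE(U)$ by definition.
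Therefore
\[
|W\setminus U|=|W\setminus U_0|+\ex(U_0)-\ex(U)\le C(\cE(U)+v),
\]
and so $t\le C(\cE(U)/v+1)$.
Lem.~\ref{lem:code}(ii), applied to $U$, gives $1\le n\le C\cM(U)$.
Altogether,
\[
n+t\le C\cM(U).
\]

By Lem.~\ref{lem:Z} and \eqref{eq:v}, every container $U$ that arises in this way satisfies
\[
\limsup_{M\to\infty}\frac{Z(U|_{\Lambda_M})}{Z(\Lambda_M\times q)}\le e^{-zv(n+t)/C}\le k^{-22(n+t)},
\]
provided that $C_0$ is large.
Now $Z_M(\sigma)\le\sum Z(U|_{\Lambda_M})$, summed over the finitely many extended codes that arise.
There are $6^n$ choices of $g$, and each of the $J+2$ sets of bricks is a subset of a set of size at most $Cnk^{12}$.
The limit superior in the proposition is therefore at most
\[
6^nk^{-22n}\bigl(1+k^{-22}\bigr)^{C(J+2)nk^{12}}\le k^{-20n}.
\]
\hfill$\square$

\subsection{Estimates for the contour and polymer weights}

\begin{lemma}\label{lem:zeta}
For every source, $|\zeta(X)|$ and $|\zeta_R(X)|$ are at most $k^{-18\#X}$.
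\end{lemma}

\begin{proof}
By \eqref{eq:basic}, we have $zL^3\le Ck^5$, and we may assume that $N$ is large and $e\eps\le\frac12$.

We first bound $\Phi$.
A tree on $l>N$ boards can be traversed in at most $2l$ steps of length less than $c$, and any $N$ consecutive steps meet at most eight blocks.
So a term of order $l$ contributes to $\Phi(Y)$ only if $\#Y\le24l/N$.
By \eqref{eq:tree},
\begin{equation}\label{eq:Phi}
|\Phi(Y)|\le Ck^5\,\#Y\,2^{-N\#Y/48}\le k^{-20\#Y}.
\end{equation}

Next, let $\gamma$ be a contour with $n_\gamma$ incorrect blocks.
Apply Prop.~\ref{prop:main} to $\sigma^\gamma$, and integrate out the boards that do not lie over $\gamma$.
By \eqref{eq:F} and Fatou's lemma,
\[
\int\lambda(\mathrm d\omega)\,e^{\cF(U_\gamma)}\le k^{-20n_\gamma},
\]
where $\omega$ ranges over compatible configurations over $\gamma$.
At distance more than $lc$ from $\gamma$, the function $\pi^{(l)}_{U_\gamma}$ equals the term of order $l$ in $\fp$.
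Hence
\[
|\cF(U_\gamma)-H(\gamma,\omega)|\le\#\gamma\sum_{l>N}12z\,2^{1-l}(L+2lc)^3\le\#\gamma.
\]

Now consider a term of \eqref{eq:zeta} with core $X_1$.
Every block of $X_1$ is incorrect or lies in $B^\nu$ for a mark $B$, and each mark gives a factor of at most $\delta$.
So the term is bounded in absolute value by
\[
(5e\,k^{-20})^{\#X_1}\prod_{Y\in\cY}2k^{-20\#Y}.
\]
Since $\cY$ covers $X\setminus X_1$, the sum of the last product over $\cY$ is at most
\[
k^{-19\#(X\setminus X_1)}\prod_{Y\subset X\text{ connected}}(1+2k^{-\#Y})\le k^{-19\#(X\setminus X_1)}e^{\#X}.
\]
There are at most $16^{\#X}$ choices of spins and marks.
Thus $|\zeta(X)|\le(Ck^{-19})^{\#X}\le k^{-18\#X}$.
The same bounds apply to $\zeta_R$.
\end{proof}

\begin{lemma}\label{lem:w}
For every covariant or localized source, the denominators in \eqref{eq:w} are nonzero, and $|w(X)|$ and $|w_R(X)|$ are at most $k^{-17\#X}$.
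\end{lemma}

\begin{proof}
We use induction on $\#\overline X$.
If $X$ has no holes, Lem.~\ref{lem:zeta} gives the claim.
Otherwise, let $\hat w$ equal $w$ on the polymers $X'$ with $\#\overline{X'}<\#\overline X$, and zero on all others.
By induction, Thm.~\ref{thm:KP} applies to $\hat w$.
Every polymer inside a hole $I$ of $X$ has $\hat w=w$.
So for each $q'\in\cQ$, the quantity $\Xi(I\mid q')$ is nonzero and is given by the cluster expansion for $\hat w$.

Suppose first that the source is covariant.
Share $\Psi(\cC)$ equally among the blocks covered by $\cC$.
The total $P$ that a block receives from all clusters of type $q'$ depends neither on the block nor, by symmetry, on $q'$.
A cluster that meets $I$ but is not contained in $I\setminus\partial I$ must meet $\partial I$.
Hence \eqref{eq:KP} gives
\[
|\log\Xi(I\mid q')-P\,\#I|\le\#\partial I.
\]
The volume terms cancel in \eqref{eq:w}, and $\sum_I\#\partial I\le26\,\#X$.
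So the product over holes is at most $e^{C\#X}$ in absolute value.

If the source is localized, compare it with the zero source, which is covariant.
Only clusters surrounding one of two blocks change.
By \eqref{eq:surround}, each $\log\Xi(I\mid q')$ changes by at most $1$.
There are at most $26\,\#X$ holes, so the product is again at most $e^{C\#X}$.
Lem.~\ref{lem:zeta} completes the induction.
\end{proof}

\section{Nematic order}

We now prove Thm.~\ref{thm:main}.
By \eqref{eq:polymerrep}, Lem.~\ref{lem:w} and Thm.~\ref{thm:KP}, for every covariant or localized source,
\begin{equation}\label{eq:final}
\log Z_R(h)=c_R+\sum_\cC\Psi_R(\cC),
\end{equation}
where $\Psi_R$ is built from the weights $w_R$ of type $q$.
If the source depends linearly on complex parameters, then the sum is analytic in them as long as $|h_B|<\delta$.

\paragraph{Construction of the states}
Let $F$ depend on the boards over $B^\nu$, with $|F|\le1$.
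Take $h_B=sF$ with $|s|\le\delta$, and all other components zero.
For large $R$, $\mu_R^q(F)$ is the derivative of \eqref{eq:final} at $s=0$, and only clusters surrounding $B$ contribute.
For any fixed $l$ and large $R$, those with $\|\cC\|<l$ lie in $\Lambda_{R-L}$, where $w_R=w$.
By \eqref{eq:surround} and Cauchy's estimate, the others contribute at most $\delta^{-1}k^{-15l}$.

So $\mu_R^q(F)$ converges, uniformly in $F$, to the corresponding expression with the infinite-volume weights.
The limits define a probability measure $\mu^q$.
It is a Gibbs measure because the interaction has finite range.
It is invariant under $L\Z^3$ because the infinite-volume weights are covariant under $L\Z^3$.

\paragraph{Symmetries}
The measure $\mu_R^q$ does not involve $L$.
Take $L=4Nc$ and $L'=(1+1/j)L$ for an integer $j\ge1$, and let $R$ run through multiples of $(j+1)L=jL'$.
The two constructions give the same limit, which is therefore invariant under $(L/j)\Z^3$.
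As $j$ is arbitrary, $\mu^q$ is invariant under a dense set of translations, and by continuity under all of them.
Covariance under permutations of the axes already holds for $\mu_R^q$.
This proves (i).
From now on $L=4Nc$.

\paragraph{One-point correlation function}
Let $\nu=0$, so that $\delta=k^{-20}$.
Let $F$ be the indicator that some board over $B$ has orientation outside $q$.
In a polymer of type $q$ consisting of a single block, that block has spin $q$, so the weight does not depend on $s$.
Only clusters with $\|\cC\|\ge2$ contribute, and \eqref{eq:surround} gives
\[
\mu^q(F)\le\delta^{-1}k^{-30}=k^{-10}.
\]
At most $2L^3/(abc)$ boards fit over a block, and $1/(abc)\le kz$ by \eqref{eq:basic}.
Hence $\rho_o^q\le2k^{-9}z\le k^{-8}z$ for $o\notin q$.

For every $o$, the Gibbs condition gives
\[
\rho_o^q=z\,\mu^q(\text{no board overlaps }(0,o))\le z.
\]
Let $o\in q$.
The probability that $(0,o)$ is overlapped by a board with orientation in $q$ is then at most $z\sum_{o'\in q}V_{oo'}\le\eps$.
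The probability that it is overlapped by any other board is at most $8k^{-10}$.
Since $\eps+8k^{-10}\le5/C_0$, this proves (ii).

\paragraph{Decay of correlations}
Let $F_i$ depend on the boards over $B_i^\nu$, with $|F_i|\le1$ and $B_1\ne B_2$.
Take $h_{B_i}=s_iF_i$ for $i=1,2$.
The covariance of $F_1$ and $F_2$ under $\mu_R^q$ is the mixed derivative of \eqref{eq:final} at $s_1=s_2=0$.
Only clusters that surround both blocks contribute.
If the blocks are $l$ steps apart, such clusters have $\|\cC\|\ge l$.
By \eqref{eq:surround} and Cauchy's estimate, the covariance is at most $\delta^{-2}k^{-15l}$ in absolute value.
Since $L<8kc$, this proves (iii).

\paragraph{Periodic Gibbs measures}
We use the standard link between differentiability of the pressure and invariant states~\cite[Ch.~6]{FV}, applied to symmetric perturbations.
Let $F$ be a real local function with $|F|\le1$ that is invariant under permutations of the axes.
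Its translates $F_B$ by $L\Z^3$ define a covariant source $h_B=sF_B$ for a suitable $\nu$.
Put
\[
G_R(s):=\prod_{B^\nu\subset\Lambda_{R-L}}(1+sF_B),
\]
and let $n_R$ be the number of factors.

By \eqref{eq:final} and \eqref{eq:KP}, $\log\mu_R^q(G_R(s))$ is analytic in $|s|<\delta$, and is bounded there by $Cn_R$ for large $R$.
So for real $s$ with $|s|\le\delta/2$,
\[
\log\mu_R^q(G_R(s))\le n_R\bigl(a_Rs+C\delta^{-2}s^2\bigr),
\]
where $a_R\in[-1,1]$ is the average of the $\mu_R^q(F_B)$.
Let $a_*$ be a limit point of the $a_R$.

For such $s$, the function $G_R(s)$ is positive and depends only on boards over $\Lambda_{R-L}$.
Consider its $\lambda$-integral over configurations in $\Lambda_R$ with any boundary condition.
This lies between $1$ and $e^{6z|\Lambda_R\setminus\Lambda_{R-L}|}$ times its integral over configurations in $\Lambda_{R-L}$.
The same is true of the constant function $1$.
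Hence $\log\mu(G_R(s))=\log\mu_R^q(G_R(s))+O(R^2)$ for every Gibbs measure $\mu$.

If $\mu$ is translation invariant, Jensen's inequality now gives
\[
\mu(\log(1+sF))\le a_*s+C\delta^{-2}s^2.
\]
Letting $s\to0$ from both sides yields $\mu(F)=a_*$.
So all translation-invariant Gibbs measures agree on symmetric local functions.
In other words, the average of $\mu$ over the six permutations of the axes is $(\#\cQ)^{-1}\sum_q\mu^q$.
In particular, $\mu\le6\sum_q\mu^q$.

By (ii) and (iii), the $\mu^q$ are distinct and mixing, hence mutually singular.
The density of $\mu$ with respect to $\sum_q\mu^q$ is translation invariant, so it is almost surely constant under each $\mu^q$.
Thus $\mu$ is a convex combination of the $\mu^q$.

Finally, let $\mu$ be periodic.
The average of its translates over a fundamental domain is a translation-invariant Gibbs measure, hence a combination of the $\mu^q$.
Being mixing, the $\mu^q$ are ergodic under the lattice of periods of $\mu$.
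By uniqueness of the ergodic decomposition, almost every translate of $\mu$ is a combination of the $\mu^q$.
By (i), so is $\mu$.
This proves (iv).
\hfill$\square$

\end{document}
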